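# Reflected rough differential equations in any dimension: uniqueness for non-degenerate fractional noise and the exact rate of penalisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Richard, Tanré and Torres proved that penalisation converges to the unique solution of a one-dimensional reflected rough differential equation of Hölder regularity above 1/3. In higher dimensions, Gassiat showed that uniqueness fails, even for fractional Brownian motion, and conjectured that non-degeneracy of the vector fields restores it. We prove this conjecture, in every dimension and for every Hurst parameter $H\in(0,1)$, in smooth domains and orthants. Non-degeneracy is needed only at the boundary, in the normal direction. One null set serves for all equations and initial conditions. The solution is Lipschitz stable under perturbations of the rough path, and the penalisation error is exactly $n^{-H+o(1)}$.

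## 1. Introduction

We study the equation
$$dY=V(Y)\,d\mathbf X+\gamma(Y)\,dK,\qquad Y_t\in D\subset\mathbb R^e, \tag{1}$$
where $\mathbf X$ is a $\beta$-Hölder rough path and $K$ increases only when $Y\in\partial D$.

**Known results.**

* *Dimension one.* Deya, Gubinelli, Hofmanová and Tindel [DGHT] proved uniqueness on the half-line for $\beta>1/3$. Richard, Tanré and Torres [RTT] allowed a moving barrier of Hölder exponent above $\max(1/2,1-\beta)$, and proved that penalisation converges at rate $n^{-\beta}$. Allan, Liu and Prömel [ALP] extended well-posedness to càdlàg drivers and barriers of finite $p$-variation, $p<3$.
* *Higher dimensions.* Aida [A] proved existence for $\beta>1/3$; see also [DGHT, ALP]. Falkowski and Słomiński [FS] proved uniqueness in orthants for $\beta>1/2$. Gassiat and Mądry [GM] treated additive fractional noise with singular drift. For Itô equations, Słomiński [S] obtained the $L^p$ penalisation rates $(\log n/n)^{1/2}$ in convex polyhedra and $(\log n/n)^{1/4}$ in convex domains.
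* *Non-uniqueness.* Gassiat [G] found an equation in the half-plane that has infinitely many solutions for almost every path of a fractional Brownian motion (fBm) with $H<1/2$. Its noise coefficient vanishes at one boundary point. In [G, Remark 2.7(2)] he conjectured that some non-degeneracy of the vector fields restores well-posedness.

To my knowledge, this conjecture has remained open, apart from equations that reduce to additive noise, and no multidimensional version of the theorem of [RTT] was known.

**What is new.** Theorem 1 proves the conjecture, extends the penalisation theorem to all dimensions and all $H$, and gives a matching lower bound on the error. It rests on Theorem 2, a deterministic result giving existence for every $\beta>0$ and a criterion for uniqueness. Theorem 3 returns to the setting of [RTT] and removes the restrictions on $\beta$ and on the Hölder regularity of the barrier.

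The obstacle to uniqueness is an integral of a $\beta$-Hölder function against the difference of two reflection terms. If the solution comes near the boundary in only $h^{-\alpha}$ time intervals of length $h$, then scale $h$ contributes a factor $h^{2\beta-\alpha}$ to this integral. Young's condition $2\beta>1$ is thus replaced by $2\beta>\alpha$. For non-degenerate equations, boundary visits are approximate record times of projections of the fBm. This lets us take both $\alpha$ and $\beta$ close to $H$.

## 2. Setting and results

Time runs over $[0,1]$. For a path $f$ and $I=[s,t]$, write $f_I=f_{s,t}=f_t-f_s$. On $\mathbb R^m$ we use the $\ell^1$ norm.

**The driver.** Let $\beta\in(0,1)$ and $N=\lfloor1/\beta\rfloor$. Let $\mathscr C^\beta$ be the space of weakly geometric $\beta$-Hölder rough paths $\mathbf X=(X^{(1)},\dots,X^{(N)})$ over a finite-dimensional space, and put
$$\|\mathbf X\|_\beta=\max_{k\le N}\sup_{s<t}|X^{(k)}_{s,t}|/(t-s)^{k\beta}.$$
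The distance $\|\mathbf X-\bar{\mathbf X}\|_\beta$ is defined by the same formula. We assume $V=(V_j)_j\in C_b^{N+2}$, and write $\Phi_{s,t}$ for the flow of the unreflected equation $dy=V(y)\,d\mathbf X$.

**The domain.** Let $D=\{\rho_1\ge0,\dots,\rho_m\ge0\}$, where $\rho:\mathbb R^e\to\mathbb R^m$ has $\nabla\rho\in C_b^2$. The reflection fields $\gamma=(\gamma_1,\dots,\gamma_m)$ belong to $C_b^1$. We assume that, for some $r_0\in(0,1]$ and all $i,j$,
$$\nabla\rho_j\cdot\gamma_i=\delta_{ij}\quad\text{on }\{|\rho_i|\le r_0\}. \tag{G}$$
For $m=1$ this is only a normalisation of a transversal field. It covers every bounded $C^3$ domain, convex or not, with normal or oblique reflection. Half-spaces, orthants and boxes with normal reflection also satisfy (G).

**Solutions.** Let $Y$ and $K=(K^1,\dots,K^m)$ be continuous, with $K_0=0$ and each $K^i$ nondecreasing. Put
$$R_{s,t}=Y_t-\Phi_{s,t}(Y_s)-\gamma(Y_s)K_{s,t}.$$
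The differential equation in (1) means that
$$\sum_{[s,t]\in\pi}|R_{s,t}|\to0\quad\text{as the mesh of the partition $\pi$ tends to }0. \tag{E}$$
For $0\le\varepsilon\le r_0$, an *$\varepsilon$-solution* is a pair satisfying (E) such that, for each $i$, $\rho_i(Y)\ge-\varepsilon$ and $dK^i$ is carried by $\{t:\rho_i(Y_t)\le0\}$. A *solution* is a $0$-solution. Remark 6 compares this with the usual definitions.

**Penalisation.** Let $\psi_n$ be Lipschitz functions with $(nx_--1)_+\le\psi_n(x)\le nx_-$. This includes $nx_-$ and the penalties of [RTT]. The penalised pair $(Y^n,K^n)$ started at $y\in D$ is defined by (E) and
$$K^{n,i}_t=\int_0^t\psi_n(\rho_i(Y^n_u))\,du .$$

**Theorem 1.** *Let $B$ be a $d$-dimensional fBm with Hurst parameter $H\in(0,1)$. There is an event of probability one, depending only on $B$, on which the following holds.*

*Let $\frac H{1+H}<\beta<H$. Let $\mathbf X\in\mathscr C^\beta$ be any rough path above $X=(B,A)$, where $A$ is any path with a Hölder exponent greater than $H$. Let $V,\rho,\gamma$ be as above, and suppose that the fields $V_1,\dots,V_d$ driven by $B$ satisfy*
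$$\inf_{y\in D,\ \rho_i(y)=0}\ \sum_{j=1}^d|\nabla\rho_i(y)\cdot V_j(y)|^2>0\qquad(1\le i\le m). \tag{ND}$$

*(a) For every $y\in D$ there is exactly one solution $(Y,K)$ with $Y_0=y$, and $(Y^n,K^n)\to(Y,K)$ uniformly.*

*(b) For every $R_0$ there is $C$, independent of $y$, such that every solution $(\bar Y,\bar K)$ driven by any $\bar{\mathbf X}\in\mathscr C^\beta$ with $\|\bar{\mathbf X}\|_\beta\le R_0$ satisfies*
$$\|Y-\bar Y\|_\infty+\|K-\bar K\|_\infty\le C\big(|y-\bar Y_0|+\|\mathbf X-\bar{\mathbf X}\|_\beta\big).$$

*(c) Suppose that $\mathbf X$ is a $\beta'$-Hölder rough path for every $\beta'\in[\beta,H)$. Then, for every $\delta>0$ and all large $n$, uniformly in $y$,*
$$\|Y-Y^n\|_\infty+\|K-K^n\|_\infty\le n^{-H+\delta}.$$
*If moreover $K\not\equiv0$, then*
$$\lim_{n\to\infty}\frac{\log\|Y-Y^n\|_\infty}{\log n}=-H,$$
*and $\{t:Y_t\in\partial D\}$ has Hausdorff and box dimension $H$.*

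The choice $A_t=t$ gives a drift. For $H>1/4$, all three parts apply to the canonical lift of fBm [FV, Ch. 15]. For smaller $H$ one may use the lift of [NT]. By (a), the solution is adapted to $\mathbf X$. Part (b) contains a Wong–Zakai theorem.

Condition (ND) is weaker than uniform ellipticity. By Gassiat's example, it cannot be dropped when $H<1/2$. The constants in Theorem 1 are random, and no moment bounds are claimed for them.

Let $\mathcal N(F,h)$ be the least number of closed intervals of length $h$ needed to cover $F\subset[0,1]$. Call a solution *$(\alpha,M)$-thin* if
$$\mathcal N\big(\{t:\min_i\rho_i(Y_t)\le h^\beta\},h\big)\le Mh^{-\alpha}\qquad(0<h\le1).$$

**Theorem 2.** *Let $\beta\in(0,1)$, and let $\mathbf X,\bar{\mathbf X}\in\mathscr C^\beta$ have norms at most $R_0$. Condition (ND) is not assumed.*

*(a) For each $y\in D$ the penalised pair exists and is unique. For $n\ge n_0$ it is a $Cn^{-\beta}$-solution. The sequence $(Y^n,K^n)$ is relatively compact in the uniform topology, and each limit point is a solution.*

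*(b) Let $(Y,K)$ be an $(\alpha,M)$-thin solution driven by $\mathbf X$, where $\beta<\alpha<2\beta$. Then every $\varepsilon$-solution $(\bar Y,\bar K)$ driven by $\bar{\mathbf X}$ satisfies*
$$\|Y-\bar Y\|_\infty+\|K-\bar K\|_\infty\le C\big(|Y_0-\bar Y_0|+\|\mathbf X-\bar{\mathbf X}\|_\beta+\varepsilon^{2-\alpha/\beta}\big).$$

*The constants depend only on $\beta,R_0,V,\rho,\gamma,r_0$ and, in (b), on $\alpha,M$.*

Only one of the two paths in (b) has to be thin.

**Theorem 3.** *Let $e=1$, $\gamma=1$, $\beta\in(0,1)$ and $\mathbf X\in\mathscr C^\beta$. Let $L$ be any continuous path, with modulus of continuity $\omega_L$, and let $y\ge L_0$. There is exactly one pair satisfying (E), $Y_0=y$, $Y\ge L$ and $\int(Y-L)\,dK=0$. It is given by*
$$Y_t=\max\Big\{\Phi_{0,t}(y),\ \max_{s\le t}\Phi_{s,t}(L_s)\Big\}.$$
*The penalised pairs, with $dK^n=\psi_n(Y^n-L)\,dt$, converge uniformly to it, and*
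$$0\le Y-Y^n\le C\big(n^{-\beta}+\omega_L(1/n)\big).$$

## 3. A priori estimates and existence

### Facts about the flow

We use the following standard estimates [FV, Theorems 10.14 and 10.26]. For vector fields in $C_b^{N+1}$, unreflected solutions $y,\bar y$ driven by $\mathbf X,\bar{\mathbf X}$ satisfy
$$|y_{s,t}|\le C(t-s)^\beta,\qquad |y_{s,t}-\bar y_{s,t}|\le C(|y_s-\bar y_s|+\theta)(t-s)^\beta,$$
where $\theta=\|\mathbf X-\bar{\mathbf X}\|_\beta$.

The maps $\Phi_{s,t}$ form a flow of diffeomorphisms, and $(\Phi,\nabla\Phi)$ solves the equation coupled with its linearisation [FV, Ch. 11]. Since $\nabla\Phi$ is bounded, the fields of this system may be truncated so as to lie in $C_b^{N+1}$. The estimates above then give
$$\|\Phi_{s,t}-\mathrm{id}\|_{C_b^1}+\operatorname{Lip}(\nabla\Phi_{s,t})\le C(t-s)^\beta,\qquad \|\Phi_{s,t}-\bar\Phi_{s,t}\|_{C_b^1}\le C\theta(t-s)^\beta. \tag{2}$$
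Composing over short intervals shows that $(\nabla\Phi_{s,t})^{-1}$ is also bounded.

Finally, $\Phi_{s,t}$ differs from its step-$N$ Euler expansion by $O((t-s)^{(N+1)\beta})$ [FV, Corollary 10.15]. In particular,
$$|\Phi_{s,t}(y)-y-V(y)X_{s,t}|\le C(t-s)^{2\beta}. \tag{3}$$

For $f\in\{\mathrm{id},\rho\}$, define
$$P^f_{s,t}=f\circ\Phi_{s,t}-f,\qquad G^f_{s,t}=(\nabla P^f_{s,t})\,\gamma .$$
The chain rule, the flow property and (2) give
$$\begin{aligned}
\|P^f_{s,t}\|_{C_b^1}+\|G^f_{s,t}\|_\infty+\operatorname{Lip}(G^f_{s,t})&\le C(t-s)^\beta,\\
\|P^f_{s,t}-\bar P^f_{s,t}\|_\infty+\|G^f_{s,t}-\bar G^f_{s,t}\|_\infty&\le C\theta(t-s)^\beta,\\
\|G^f_{u,t}-G^f_{u',t}\|_\infty&\le C|u-u'|^\beta.
\end{aligned} \tag{4}$$

The next lemma is a form of the Doss–Sussmann transformation, which is also used in [RTT].

**Lemma 4.** *Condition (E) is equivalent to*
$$\Phi_{t,1}(Y_t)=\Phi_{0,1}(Y_0)+\int_0^t\nabla\Phi_{u,1}(Y_u)\gamma(Y_u)\,dK_u\qquad(0\le t\le1). \tag{5}$$
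*It implies, for $f\in\{\mathrm{id},\rho\}$ and $s\le t$,*
$$f(Y_t)-f(Y_s)=P^f_{s,t}(Y_s)+\int_s^t\big((\nabla f)\gamma+G^f_{u,t}\big)(Y_u)\,dK_u. \tag{6}$$

*Proof.* Put $F_u=f\circ\Phi_{u,t}$. For $u\le u'\le t$ we have $F_u(Y_u)=F_{u'}(\Phi_{u,u'}(Y_u))$. Therefore
$$F_{u'}(Y_{u'})-F_u(Y_u)=\big(\nabla F_u(Y_u)+o(1)\big)\big(\gamma(Y_u)K_{u,u'}+R_{u,u'}\big),$$
with $o(1)$ uniform as $u'-u\to0$. Under (E), summing over partitions gives (5) and (6).

Conversely, assume (5), and take $f=\mathrm{id}$ and $t=1$. The left side is then $(\nabla F_u(Y_u)\gamma(Y_u)+o(1))K_{u,u'}$. Since $\nabla F_u$ has bounded inverse, $|R_{u,u'}|=o(1)|K_{u,u'}|$. This gives (E). ∎

For an $\varepsilon$-solution, put $w=\rho(Y)-K$. By (G), $(\nabla\rho\,\gamma)(Y)\,dK=dK$. Hence (6) becomes
$$w_{s,t}=P^\rho_{s,t}(Y_s)+\int_s^tG^\rho_{u,t}(Y_u)\,dK_u. \tag{7}$$

**Lemma 5.** *An $\varepsilon$-solution on $[0,\tau]\subset[0,1]$ satisfies*
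$$|Y_{s,t}|+|K_{s,t}|\le C\big((t-s)^\beta+\varepsilon\big),\qquad |w_{s,t}|\le C(t-s)^\beta .$$

*Proof.* By (7) and (4), $|w_{s,t}|\le C(t-s)^\beta(1+|K_{s,t}|)$. If $K^i_{s,t}>0$, let $u$ be the last point of the support of $dK^i$ in $[s,t]$. Then
$$K^i_{s,t}=\rho_i(Y_u)-\rho_i(Y_s)-w^i_{s,u}\le\varepsilon+C(t-s)^\beta(1+|K_{s,t}|).$$
Sum over $i$. When $t-s$ is below a fixed constant, the term $|K_{s,t}|$ on the right can be absorbed. Longer intervals split into a bounded number of such intervals. This proves the bound on $K$. The other two follow from (6) and (7). ∎

**Remark 6.** In (E), the flow may be replaced by its Euler expansion. Solutions in the Davie or controlled-path sense of [A, DGHT, RTT] have an Euler remainder bounded by a control raised to a power greater than one, so they satisfy (E). Conversely, for our solutions, (6) and Lemma 5 give $|R_{s,t}|\le C(t-s)^\beta|K_{s,t}|$. Their Euler remainder is thus at most $C(t-s+|K_{s,t}|)^{(N+1)\beta}$, which is Davie's condition.

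### Proof of Theorem 2(a)

By (5), the penalised equation is equivalent to an ordinary differential equation for $\Phi_{t,1}(Y^n_t)$. Its right side is continuous, locally Lipschitz in space, and of linear growth. So it has a unique global solution.

Let $\tau$ be the first time at which $\min_i\rho_i(Y^n)=-r_0$, or $\tau=1$ if there is none. On $[0,\tau]$ the penalised pair is an $r_0$-solution, so Lemma 5 applies.

Put $x=\rho_i(Y^n)$, and suppose that $x_t<-2n^{-\beta}$ for some $t\le\tau$. Let $s$ be the last earlier time with $x_s=-2n^{-\beta}$. On $[s,t]$ we have $\psi_n(x)\ge n^{1-\beta}$. Hence
$$x_t\ge-2n^{-\beta}-C(t-s)^\beta+n^{1-\beta}(t-s)\ge-n^{-\beta}\Big(2+\sup_{\xi\ge0}(C\xi^\beta-\xi)\Big).$$
For large $n$ this forces $\tau=1$, and the pair is a $Cn^{-\beta}$-solution.

Lemma 5 now gives $|Y^n_{s,t}|+|K^n_{s,t}|\le C((t-s)^\beta+n^{-\beta})$. Each pair is continuous, so the sequence is equicontinuous, and hence relatively compact.

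Along a uniformly convergent subsequence the measures $dK^{n,i}$ converge weakly. Identity (5) and the identities $\int\rho_i(Y^n)_+\,dK^{n,i}=0$ therefore pass to the limit. The limit path stays in $D$, so the limit is a solution. ∎

## 4. Stability of thin solutions

The first lemma is a local inequality for the one-dimensional Skorokhod problem, in the spirit of the variation estimates of [FS]. Its first two terms telescope over a partition.

**Lemma 7.** *Let $x\ge0$ and $\bar x\ge-\varepsilon$ be continuous on $[s,t]$. Let $k,\bar k$ be continuous and nondecreasing, with $dk$ carried by $\{x=0\}$ and $d\bar k$ by $\{\bar x\le0\}$. Put $\zeta=x-\bar x$, $\kappa=k-\bar k$ and $z=\zeta-\kappa$. Then*
$$|\kappa_{s,t}|\le|\zeta_s|-|\zeta_t|+3\operatorname{osc}_{[s,t]}z+2\varepsilon .$$

*Proof.* Write $\omega=\operatorname{osc}_{[s,t]}z$. On $\{\zeta>\varepsilon\}$ we have $x>0$, so $d\kappa\le0$. On $\{\zeta<0\}$ we have $\bar x>0$, so $d\kappa\ge0$. Thus, if $|\zeta|>\varepsilon$ on $(u,t]$ and $\sigma$ is its sign there,
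$$0\le|\kappa_{u,t}|=-\sigma\kappa_{u,t}\le|\zeta_u|-|\zeta_t|+\omega .$$
If $|\zeta|>\varepsilon$ throughout $[s,t]$, take $u=s$ to conclude.

Otherwise, let $u$ be the last time with $|\zeta_u|\le\varepsilon$. The display gives $|\zeta_t|\le\varepsilon+\omega$, which is also true if $u=t$. Then
$$|\kappa_{s,t}|\le|\zeta_s|+|\zeta_t|+\omega\le|\zeta_s|-|\zeta_t|+2\varepsilon+3\omega.\qquad∎$$

Fix an interval $[a,b]$ of length $\ell$. Let $\mathcal D_k$ be its partition into closed intervals of length $h_k=2^{-k}\ell$. For a continuous path $\kappa$ of bounded variation and $I\in\mathcal D_k$, put
$$E_I=\sum_{j>k}h_j^\beta\sum_{J\in\mathcal D_j,\ J\subset I}|\kappa_J| .$$
The second lemma is the usual dyadic form of Young's argument.

**Lemma 8.** *Let $I=[s,s']\in\mathcal D_k$ and $t\in I$. If $g$ has $\beta$-Hölder seminorm $[g]_\beta$ on $[s,t]$ and $g_t=0$, then $\big|\int_s^tg\,d\kappa\big|\le[g]_\beta E_I$.*

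*Proof.* Extend $g$ by zero to $I$; its seminorm does not change. Let $\Sigma_j$ be the right-endpoint Riemann sum over the intervals of $\mathcal D_j$ contained in $I$. Then $\Sigma_k=0$, and $\Sigma_j$ tends to the integral. Also
$$|\Sigma_j-\Sigma_{j-1}|\le[g]_\beta\, h_j^\beta\sum_{J\in\mathcal D_j,\ J\subset I}|\kappa_J|.$$
Sum over $j>k$. ∎

### Proof of Theorem 2(b)

Set
$$\Delta=Y-\bar Y,\quad\kappa=K-\bar K,\quad\zeta=\rho(Y)-\rho(\bar Y),\quad z=\zeta-\kappa,\quad \nu=2-\alpha/\beta\in(0,1).$$
We work on an interval $[a,b]$ whose length $\ell$ is a small constant, chosen below. Until that choice, no constant $C$ depends on $\ell$. We may assume $\varepsilon\le\ell^\beta$, since otherwise the theorem follows from Lemma 5. Thus
$$|K_{a,b}|+|\bar K_{a,b}|\le C\ell^\beta. \tag{8}$$
Define
$$\eta=\sup_{[a,b]}|\Delta|+\theta+\varepsilon,\qquad S_k=\sum_{I\in\mathcal D_k}|\kappa_I|,\qquad S=E_{[a,b]}=\sum_{k\ge1}h_k^\beta S_k .$$
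By (8), $S_k\le C\ell^\beta$, so $S$ is finite. For every partition $\mathcal P$ of $[a,b]$ into dyadic intervals, $\sum_{I\in\mathcal P}E_I\le S$.

**Step 1: one dyadic interval.** Let $I=[s,s']$ be dyadic and $t\in I$. By (7),
$$z_{s,t}=P^\rho_{s,t}(Y_s)-\bar P^\rho_{s,t}(\bar Y_s)+\int_s^t\big[G^\rho_{u,t}(Y_u)-\bar G^\rho_{u,t}(\bar Y_u)\big]d\bar K_u+\int_s^tG^\rho_{u,t}(Y_u)\,d\kappa_u .$$
By (4) and (8), everything except the last integral is bounded by $C\eta|I|^\beta$.

The function $u\mapsto G^\rho_{u,t}(Y_u)$ vanishes at $t$. By (4) and Lemma 5, its $\beta$-Hölder seminorm is at most $C$. So Lemma 8 bounds the last integral by $CE_I$.

Hence $\operatorname{osc}_Iz\le C(\eta|I|^\beta+E_I)$. Applying Lemma 7 to each coordinate and summing gives
$$|\kappa_{s,t}|\le|\zeta_s|-|\zeta_t|+C\big(\eta|I|^\beta+E_I+\varepsilon\big). \tag{9}$$

**Step 2: one scale.** Let $\Lambda=\max(1,\operatorname{Lip}\rho)$. Call $k$ *coarse* if $h_k^\beta\ge\Lambda\eta$. Let $\mathcal Z$ be the intersection of $[a,b]$ with the union of the supports of all the $dK^i$ and $d\bar K^i$.

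At each $t\in\mathcal Z$, either some $\rho_i(Y_t)=0$ or some $\rho_i(\bar Y_t)\le0$. In both cases $\min_i\rho_i(Y_t)\le\Lambda\eta$. So, for coarse $j$, thinness of $Y$ implies that at most $3Mh_j^{-\alpha}$ intervals of $\mathcal D_j$ meet $\mathcal Z$.

Fix a coarse $k$. Starting from $[a,b]$, repeatedly bisect every interval that meets $\mathcal Z$, stopping at generation $k$. The resulting partition $\mathcal P$ has at most $Ch_j^{-\alpha}$ intervals of generation $j$, for each $j\le k$. The path $\kappa$ is constant on those of generation less than $k$. Therefore $S_k=\sum_{I\in\mathcal P}|\kappa_I|$.

Sum (9) over $\mathcal P$. The terms in $\zeta$ telescope, and $|\zeta_a|\le\Lambda\eta$. Since $\alpha>\beta$,
$$S_k\le\Lambda\eta+C\sum_{j\le k}h_j^{-\alpha}(\eta h_j^\beta+\varepsilon)+CS\le C\big(\eta h_k^{\beta-\alpha}+\varepsilon h_k^{-\alpha}+S\big). \tag{10}$$

**Step 3: all scales.** Multiply (10) by $h_k^\beta$ and sum over coarse $k$. These satisfy $h_k\ge\varepsilon^{1/\beta}$, and $2\beta>\alpha$. So
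$$\sum_{k\text{ coarse}}h_k^\beta S_k\le C\big(\eta\ell^{2\beta-\alpha}+\varepsilon^\nu+\ell^\beta S\big).$$
Over the remaining $k$ we have $\sum h_k^\beta\le C\eta$ and $S_k\le C\ell^\beta$. These scales contribute at most $C\eta\ell^\beta\le C\eta\ell^{2\beta-\alpha}$.

For small $\ell$ we can absorb the term $C\ell^\beta S$, and obtain
$$S\le C\big(\eta\ell^{2\beta-\alpha}+\varepsilon^\nu\big). \tag{11}$$

**Step 4: conclusion.** Taking $I=[a,b]$ in (9) gives
$$\sup_{t\in[a,b]}|\kappa_{a,t}|\le C\big(|\Delta_a|+\eta\ell^\beta+S+\varepsilon\big). \tag{12}$$
Next subtract the identities (6) for $Y$ and $\bar Y$, with $f=\mathrm{id}$. By (4) and (8),
$$|\Delta_t|\le|\Delta_a|+C\eta\ell^\beta+\Big|\int_a^tg_u\,d\kappa_u\Big|,\qquad g_u=(\gamma+G^{\mathrm{id}}_{u,t})(Y_u).$$
Lemma 8, applied to $g-g_t$, bounds the integral by $C(|\kappa_{a,t}|+S)$. Together with (11) and (12), this yields
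$$\sup_{[a,b]}|\Delta|+\sup_{t\in[a,b]}|\kappa_{a,t}|\le C\big(|\Delta_a|+\varepsilon^\nu\big)+C\ell^{2\beta-\alpha}\eta .$$
Choose $\ell$ to be the reciprocal of an integer, small enough that also $C\ell^{2\beta-\alpha}\le1/2$. By the definition of $\eta$, the left side is then at most $C(|\Delta_a|+\theta+\varepsilon^\nu)$. Iterating over $1/\ell$ consecutive intervals proves the theorem. ∎

## 5. Approximate records of fractional Brownian motion

For a unit vector $v\in\mathbb R^d$, $s\in[0,1]$ and $0<h\le r\le1$, define
$$\mathcal R(v,s,r,h)=\big\{t\in[s,s+r]\cap[0,1]:\ v\cdot B_{u,t}\le h^H\text{ for all }u\in[s,t]\big\}.$$
These are the times at which $v\cdot B$ is within $h^H$ of its minimum since time $s$.

**Proposition 9.** *Almost surely, for every $\delta>0$ there is $C_\delta<\infty$ such that, for all $v,s,r,h$,*
$$\mathcal N\big(\mathcal R(v,s,r,h),h\big)\le C_\delta\,h^{-\delta}(r/h)^H. \tag{13}$$

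Benigni, Cosco, Shapira and Wiese [BCSW] proved that the record set of a scalar fBm has dimension $H$. We use their link, by time reversal, between records and persistence probabilities. To get uniformity in $v,s,r,h$, we bound all moments of the number of records.

Let $b$ be a scalar fBm on $[0,\infty)$. Molchan's theorem [M] states that
$$\mathbb P\big(\sup\nolimits_{[0,1]}b\le a\big)=a^{(1-H)/H+o(1)}\qquad(a\downarrow0).$$
The Cameron–Martin space of $b$ on $[0,1]$ is the image of $L^2$ under fractional integration of order $H+\frac12$ [DU]. It contains $x\mapsto2x$, which is the image of a multiple of $x^{1/2-H}$. The corresponding Cameron–Martin density has moments of all orders. Hölder's inequality therefore gives, for $0<\vartheta<1-H$ and all $a>0$,
$$\mathbb P\big(b_x\le a+2x\text{ for all }x\in[0,1]\big)\le C_\vartheta\, a^{\vartheta/H}. \tag{14}$$

**Lemma 10.** *Let $0<\delta<1-H$ and $c=2+1/H$. For integers $1\le l\le n$, put*
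$$Q=\#\{k\in\{1,\dots,l\}:\ b_{u,k}\le n^\delta\text{ for all }u\in[0,k]\}.$$
*Then $\mathbb P(Q>n^{(c+1)\delta}l^H)$ decays faster than every power of $n$, uniformly in $l$.*

*Proof.* We use the Mandelbrot–Van Ness representation of $b$ by a two-sided Wiener process $W$. For an integer $j\ge0$ and $u>j$, it gives $b_u=\hat b^j_u+\tilde b^j_u$, where
$$\tilde b^j_u=c_H\int_j^u(u-x)^{H-1/2}dW_x,\qquad \frac{d}{du}\hat b^j_u=c_H(H-\tfrac12)\int_{-\infty}^j(u-x)^{H-3/2}dW_x .$$
For integers $0\le j<k\le n$, set
$$\xi_{j,k}=(k-j)^{1-H}\sup_{(j+k)/2\le u\le k}\Big|\frac d{du}\hat b^j_u\Big| .$$
By scaling, the law of $\xi_{j,k}$ does not depend on $j,k$. It is the supremum norm of a continuous Gaussian process, so it has Gaussian tails.

Put $\mathcal G_{j,k}=\{\xi_{j,k}\le n^{\delta(1-H)}\}$ and $\mathcal G=\bigcap_{j<k}\mathcal G_{j,k}$. Then $\mathbb P(\mathcal G^c)$ decays faster than every power of $n$. Take $n$ so large that $\mathbb P(\mathcal G)\ge1/2$ and $n^\delta\ge2$.

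Let $\tau=(k-j)n^{-\delta}$. On $\mathcal G_{j,k}$, the derivative of $\hat b^j$ is bounded by $\tau^{H-1}$ on $[k-\tau,k]$. Define
$$\mathcal E_{j,k}=\big\{\tilde b^j_{k-x,k}\le n^\delta+\tau^{H-1}x\text{ for all }x\in[0,\tau]\big\}.$$
This event depends only on the increments of $W$ in $[j,k]$, so it is independent of $\mathcal G_{j,k}$.

On $\mathcal E_{j,k}\cap\mathcal G_{j,k}$ we have $b_{k-x,k}\le n^\delta+2\tau^{H-1}x$ for all $x\in[0,\tau]$. The process $x\mapsto\tau^{-H}b_{k-\tau x,k}$ is an fBm on $[0,1]$. So (14), with $\vartheta=1-H-\delta$, gives
$$\mathbb P(\mathcal E_{j,k})\le2\,\mathbb P(\mathcal E_{j,k}\cap\mathcal G_{j,k})\le C(n^\delta\tau^{-H})^{\vartheta/H}\le Cn^{c\delta}(k-j)^{H-1}.$$

Suppose that $\mathcal G$ occurs and that $k_1<\dots<k_p$ are all counted by $Q$. Then the events $\mathcal E_{0,k_1},\mathcal E_{k_1,k_2},\dots,\mathcal E_{k_{p-1},k_p}$ all occur. These events are independent, so
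$$\mathbb E\Big[\binom Qp\mathbf 1_{\mathcal G}\Big]\le\Big(Cn^{c\delta}\sum_{k=1}^lk^{H-1}\Big)^p\le\big(Cn^{c\delta}l^H\big)^p .$$
Since $\binom Qp\ge(Q/p)^p$ for $Q\ge p$, Markov's inequality gives
$$\mathbb P\big(\{Q>n^{(c+1)\delta}l^H\}\cap\mathcal G\big)\le C_p\,n^{-p\delta}.$$
As $p$ is arbitrary, the lemma follows. ∎

*Proof of Proposition 9.* Take $B$ to be defined on $[0,\infty)$, and fix a small rational $\delta>0$. For each $n$, choose a $1/n$-net of the unit sphere with $O(n^d)$ points. For $v'$ in this net and $a\in\{0,\dots,n\}$, the process
$$x\mapsto n^H\,v'\cdot B_{a/n,(a+x)/n}$$
is a scalar fBm. Let $Q(v',a,l)$ be its count from Lemma 10. There are polynomially many triples $(v',a,l)$. By Borel–Cantelli, almost surely, for all large $n$ and all these triples,
$$Q(v',a,l)\le n^{(c+1)\delta}l^H.$$
Also, $B$ is almost surely $(H-\delta/2)$-Hölder on $[0,1]$.

Given $v,s,r,h$, take $n=\lceil1/h\rceil$, $a=\lceil ns\rceil$, $l=\lfloor nr\rfloor$, and $v'$ in the net with $|v-v'|\le1/n$. Let $t\in\mathcal R(v,s,r,h)$ satisfy $t\ge(a+1)/n$. Put $k=\lfloor nt\rfloor-a\in\{1,\dots,l\}$ and $t'=(a+k)/n$. For $u\in[a/n,t']$,
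$$v'\cdot B_{u,t'}\le v\cdot B_{u,t}+|B_{t',t}|+\tfrac1n|B_{u,t'}|\le h^H+Cn^{-H+\delta/2}+C/n\le n^{\delta-H},$$
provided $n$ is large. So $k$ is counted by $Q(v',a,l)$.

Hence $\mathcal R(v,s,r,h)$ is covered by $Q(v',a,l)+2$ intervals of length $1/n\le h$. This number is at most $Ch^{-(c+1)\delta}(r/h)^H$. Values of $h$ bounded away from zero only affect the constant. Since $\delta$ is arbitrarily small, (13) follows. ∎

## 6. Proof of Theorem 1

The event in Theorem 1 is that of Proposition 9. The rest of the argument is deterministic.

**Proposition 11.** *Assume (13) and the hypotheses of Theorem 1. For every*
$$\alpha>\alpha_\beta:=1+\beta-\beta/H$$
*there is $M$ such that every solution driven by $\mathbf X$ is $(\alpha,M)$-thin.*

*Proof.* Fix $i$, and put $v(y)=(\nabla\rho_i(y)\cdot V_j(y))_{j\le d}$. This function is Lipschitz. If $y\in D$ and $\rho_i(y)<r_0$, then by (G), following $-\gamma_i$ for time $\rho_i(y)$ leads to $D\cap\{\rho_i=0\}$. So (ND) provides $c_0\in(0,1)$ such that
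$$|v(y)|\ge2c_0\quad\text{whenever }y\in D\text{ and }\rho_i(y)\le c_0 .$$

Let $(Y,K)$ be a solution, and define
$$F(h)=\{t:\rho_i(Y_t)\le c_0h^H\},\qquad\phi(h)=h^H\mathcal N(F(h),h).$$
Since $2\beta>H$, we can choose $\mu\in(H,2\beta]$ such that $A$ is $\mu$-Hölder. Fix $q\in(1,\mu/H)$. We compare the scale $h$ with the larger scale $r=h^{1/q}$.

Because $F(h)\subset F(r)$, we can cover $F(h)$ by at most $\mathcal N(F(r),r)$ intervals $[s,s+r]$. After discarding some and moving the others to the right, we may assume that each has $s\in F(h)$.

Let $s\le u\le t\le\min(s+r,1)$. By (7), (3), (4) and Lemma 5,
$$w^i_{u,t}=\nabla\rho_i(Y_u)V(Y_u)X_{u,t}+O(r^{2\beta})=v(Y_s)\cdot B_{u,t}+O(r^\mu).$$
If $t\in F(h)$, we also have
$$w^i_{u,t}=\rho_i(Y_t)-\rho_i(Y_u)-K^i_{u,t}\le c_0h^H .$$
Since $r^\mu=o(h^H)$, it follows that $v(Y_s)\cdot B_{u,t}\le2c_0h^H$ for small $h$. Thus
$$F(h)\cap[s,s+r]\subset\mathcal R\big(v(Y_s)/|v(Y_s)|,\,s,\,r,\,h\big).$$

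By (13), for each $\delta>0$ there is $h_0\in(0,1)$, independent of the solution, such that
$$\phi(h)\le C_\delta h^{-\delta}\phi(h^{1/q})\le h^{-2\delta}\phi(h^{1/q})\qquad(h\le h_0).$$
Iterate until the argument exceeds $h_0$, where $\phi\le2/h_0$. This gives $\phi(h)\le Ch^{-2\delta q/(q-1)}$. Renaming $\delta$, we have shown that, for every $\delta>0$,
$$\mathcal N(F(h),h)\le C_\delta h^{-H-\delta}\qquad(0<h\le1). \tag{15}$$

Finally, for small $h$, define $h'\in[h,1]$ by $c_0(h')^H=h^\beta$. Then
$$\mathcal N\big(\{t:\rho_i(Y_t)\le h^\beta\},h\big)\le\frac{2h'}h\,\mathcal N(F(h'),h')\le Ch^{-\alpha_\beta-\delta}.$$
Summing over $i$ completes the proof. ∎

**Parts (a) and (b).** The condition $\frac H{1+H}<\beta<H$ says exactly that $\beta<\alpha_\beta<2\beta$. Choose $\alpha\in(\alpha_\beta,2\beta)$.

A solution exists by Theorem 2(a), and it is $(\alpha,M)$-thin by Proposition 11. Theorem 2(b) with $\varepsilon=0$ gives uniqueness and part (b). With $\varepsilon=Cn^{-\beta}$ it gives, for $n\ge n_0$ and uniformly in $y$,
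$$\|Y-Y^n\|_\infty+\|K-K^n\|_\infty\le Cn^{-(2\beta-\alpha)}. \tag{16}$$

**Part (c), upper bound.** We may now let $\beta\uparrow H$. Then $\alpha_\beta\to H$, so the exponent $2\beta-\alpha$ in (16) can be taken arbitrarily close to $H$.

**Part (c), lower bound.** Put $e_n=\|Y-Y^n\|_\infty$. Since $Y$ stays in $D$, we have $\psi_n(\rho_i(Y^n))\le n\Lambda e_n$. Moreover, this penalty vanishes outside the set $\{t:\rho_i(Y_t)\le\Lambda e_n\}$.

By thinness at scale $h=(\Lambda e_n)^{1/\beta}$, that set has Lebesgue measure at most $Mh^{1-\alpha}$. Hence, for large $n$,
$$|K^n_1|\le Cn\,e_n^{(1+\beta-\alpha)/\beta}.$$
This also holds if $e_n=0$, because then $K^n=0$. The left side tends to $|K_1|>0$. Therefore
$$e_n\ge C^{-1}n^{-\beta/(1+\beta-\alpha)}$$
for large $n$. The exponent $\beta/(1+\beta-\alpha)$ tends to $H$ as $\alpha,\beta\to H$.

**Part (c), dimension.** By (15), the set $\{t:Y_t\in\partial D\}$ has upper box dimension at most $H$. It carries the nonzero measure $\sum_idK^i$. By Lemma 5, for every $\beta<H$ this measure gives mass $O(h^\beta)$ to intervals of length $h$. By the mass distribution principle, the Hausdorff dimension is at least $H$. ∎

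## 7. Proof of Theorem 3

In dimension one there is $J\ge1$ with $J^{-1}\le\Phi_{t,1}'\le J$ for all $t$. Put
$$Z_t=\Phi_{t,1}(Y_t),\qquad Z^n_t=\Phi_{t,1}(Y^n_t),\qquad\lambda_t=\Phi_{t,1}(L_t).$$
By Lemma 4, (E) is equivalent to $dZ_t=\Phi'_{t,1}(Y_t)\,dK_t$. So the problem is to find a continuous nondecreasing $Z\ge\lambda$, started at $\Phi_{0,1}(y)$, that increases only on $\{Z=\lambda\}$. By Skorokhod's lemma, the unique such path is
$$Z_t=\max\big(Z_0,\ \max_{s\le t}\lambda_s\big).$$
Applying $\Phi_{t,1}^{-1}$ gives the stated formula.

The penalised path solves the well-posed ordinary differential equation
$$\dot Z^n_t=\Phi'_{t,1}(Y^n_t)\,\psi_n(Y^n_t-L_t).$$
Thus $Z^n$ is nondecreasing, and it increases only when $Z^n<\lambda$. Hence $Z^n\le Z$.

Let $a=C(n^{-\beta}+\omega_L(1/n))$. By (2), for $C$ large enough, $|\lambda_{s,t}|\le a(1+n(t-s))$. Put $a'=J^2a+J/n$. Whenever $\lambda-Z^n\ge a'$, we have $L-Y^n\ge Ja+1/n$, and so $\dot Z^n\ge na$.

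If $\lambda_t-Z^n_t>a'$, let $s$ be the last earlier time at which this difference equals $a'$. Then
$$\lambda_t-Z^n_t\le a'+a(1+n(t-s))-na(t-s)=a'+a.$$
So $\lambda-Z^n\le a+a'$ everywhere. As $Z^n$ is nondecreasing, $0\le Z-Z^n\le a+a'$. Therefore $0\le Y-Y^n\le J(a+a')$, which is the claimed bound.

Finally, $dZ^n\to dZ$ weakly, so $K^n_t=\int_0^t\Phi'_{u,1}(Y^n_u)^{-1}dZ^n_u$ tends to $K_t$ for each $t$. The convergence is uniform because these paths are monotone and $K$ is continuous. ∎
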